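# Enriching edges break the $n^{3/2}$ barrier for matching in general graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players who share the edges of an arbitrary $n$-vertex graph can find a maximum matching deterministically with $\tilde O(n^{7/5})$ bits of communication. The best previous bound was $\tilde O(n^{3/2})$. The same algorithm gives a quantum algorithm with $\tilde O(n^{17/10})$ adjacency-matrix queries, which settles the open question of whether $O(n^{7/4})$ can be improved. The proof is a quantitative version of the enriching-edge argument that Aharoni, Berger, Chudnovsky, Howard and Seymour used for rainbow matchings.

## 1. Introduction

Let $G$ be an unknown graph on a known set $V$ of $n\ge2$ vertices. We want to find a maximum matching of $G$ in three standard models. In all three, local computation is free.

* **Communication.** The edges are split between two players, and we count the bits they exchange.
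* **OR queries.** A query asks whether a given set of pairs contains an edge.
* **Quantum queries.** The algorithm has quantum access to the adjacency matrix and may err with probability $1/3$.

### Previous results

For bipartite graphs, Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai [3] obtained $O(n\log^2n)$ bits or OR queries, and $O(n^{3/2}\log^2n)$ quantum queries. These nearly match the lower bounds of $\Omega(n\log n)$ for deterministic communication [7] and $\Omega(n^{3/2})$ for quantum queries [14]. Their method is a cutting-plane method on the dual linear program. For general graphs that program has exponentially many variables, and they left this case open.

For general graphs, the best known communication bound is $\tilde O(n^{3/2})$. It follows by simulating the Micali–Vazirani algorithm, and Cheng, Jiang, Sawettamalya and Yu [4] gave a simple protocol with this cost in 2026. I know of no better randomized bound.

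The best known quantum bound is $O(n^{7/4})$, due to Kimmel and Witter [9]. Improving it is stated as an open problem in [2].

### New results

A *search query* names a set of pairs. The answer is some edge of $G$ in that set, or the statement that there is none. Write $\nu(G)$ for the matching number.

**Theorem 1.** A deterministic algorithm finds a maximum matching of any graph with $O(n^{7/5}\log^4n)$ search queries.

**Corollary 2.** A maximum matching of any graph can be found

1. deterministically, with $O(n^{7/5}\log^5n)$ bits of communication;
2. deterministically, with $O(n^{7/5}\log^5n)$ OR queries;
3. with $O(n^{17/10}\log^2n)$ quantum queries.

The main step is an approximation result.

**Theorem 3.** For every integer $r\ge2$, a deterministic algorithm finds a matching of size at least $\nu(G)-3n/r^3-1$ with $O(nr^2\log^4n)$ search queries.

Thus an additive error of $\zeta n+1$ costs $\tilde O(n\zeta^{-2/3})$, compared with $\tilde O(n/\zeta)$ for the first phase of [4].

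These bounds do not meet the lower bounds, and whether $\tilde O(n)$ bits suffice remains open. No claim is made about running time.

### The idea

Aharoni, Berger, Chudnovsky, Howard and Seymour [1] call an edge *enriching* if adding it enlarges the set of vertices reachable by alternating paths. Using the Gallai–Edmonds decomposition, they show that every augmenting path contains an enriching edge. So one edge always makes measurable progress, even when no single edge enlarges the matching. In our setting this gives $O(n)$ queries per augmentation (Section 3).

To pay for many augmentations at once, we replace the Gallai–Edmonds decomposition by a central fractional certificate, and the reachable set by a weighted volume. We then prove the two halves of their argument in this new form:

* every sufficiently large matching contains an enriching edge (Lemma 7);
* every enriching edge shrinks the volume by a constant factor (Lemma 10).

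As in [3], the volume argument is a centre-of-gravity method. We cannot afford it in the full space of certificates, so we run it on a low-dimensional linear sketch. A log-determinant weight controls the quantities that the sketch misses.

## 2. Tools

Put $\operatorname{def}(H)=n-2\nu(H)$. If $H-A$ has at least $c$ odd components, then clearly $\operatorname{def}(H)\ge c-|A|$. We use five published results.

**Gallai–Edmonds** (see [11]). Let $D(H)$ be the set of vertices missed by some maximum matching of $H$. Let $A(H)$ be the set of vertices outside $D(H)$ with a neighbour in $D(H)$. All components of $H[D(H)]$ are odd, and their number is $|A(H)|+\operatorname{def}(H)$.

**Prékopa–Leindler** (see [12]). Let $f_0,f_1,f\ge0$ be integrable on $\mathbb R^d$, with $f(\frac{x+x'}2)^2\ge f_0(x)f_1(x')$ for all $x,x'$. Then $(\int f)^2\ge\int f_0\int f_1$.

**Grünbaum's inequality** (see [12]). If $\theta\in\mathbb R^d$ has a log-concave density and $\lambda$ is linear, then $\Pr[\lambda(\theta)\ge\mathbb E\lambda(\theta)]\ge1/\mathrm e$.

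**Kashin; Garnaev–Gluskin** [8, 6]. There is an absolute constant $C$ with the following property. For $1\le m<n$, some subspace $X\subseteq\mathbb R^n$ of codimension $m$ satisfies $\|x\|_2\le C\sqrt{\ln(\mathrm en)/m}\,\|x\|_1$ for all $x\in X$.

**Lin–Lin** [10]. Suppose a deterministic algorithm computes a function by reading at most $T$ input bits. Suppose also that some rule for guessing each bit before it is read is wrong at most $Q$ times on every input. Then the function has bounded-error quantum query complexity $O(\sqrt{TQ})$.

The next lemma is the standard dual certificate of compressed sensing. Throughout, $\eta=1/8$.

**Lemma 4.** For $1\le s\le n$ there is a subspace $U\subseteq\mathbb R^V$ of dimension $O(s\log n)$ with the following property. For every $T\subseteq V$ with $|T|\le s$ and every $a\in[-1,1]^T$, some $\varphi\in U$ equals $a$ on $T$ and has $|\varphi_h|\le\eta$ for all $h\notin T$.

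*Proof.* Let $m=\lceil81C^2s\ln(\mathrm en)\rceil$. If $m\ge n$, take $U=\mathbb R^V$. Otherwise take $U=X^\perp$, with $X$ as above. For $x\in X$ we have $\|x_T\|_1\le\sqrt s\|x\|_2\le\|x\|_1/9$, and hence
$$|\langle a,x_T\rangle|\le\eta\|x_{V\setminus T}\|_1 .$$
So $x_{V\setminus T}\mapsto\langle a,x_T\rangle$ is a well-defined functional of norm at most $\eta$ on a subspace of $\ell_1(V\setminus T)$. By Hahn–Banach it is represented by some $\psi\in[-\eta,\eta]^{V\setminus T}$. Let $\varphi$ equal $a$ on $T$ and $-\psi$ elsewhere. Then $\varphi\perp X$. ∎

## 3. From an approximate matching to a maximum one

This step is the argument of [1] in query form. An equivalent step ends the protocol of [4].

**Lemma 5.** Given a matching of $G$ of size at least $\nu(G)-\gamma$, one can find a maximum matching with at most $(\gamma+1)(n+1)$ search queries.

*Proof.* Maintain a known subgraph $H\subseteq G$, initially the given matching. Query all pairs $uv$ such that $u$ lies in a component $B$ of $H[D(H)]$ and $v\notin B\cup A(H)$.

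If $G$ has no such edge, every such $B$ is an odd component of $G-A(H)$. Then $\operatorname{def}(G)\ge\operatorname{def}(H)$, so a maximum matching of $H$ is maximum in $G$.

Otherwise let $H'=H+uv$ for the edge returned. Suppose $\nu(H')=\nu(H)$. Then $D(H')\supseteq D(H)$. If these sets were equal, the new edge would either merge two components of $H[D(H)]$ or add $v$ to $A(H)$. In both cases Gallai–Edmonds would give $\operatorname{def}(H')<\operatorname{def}(H)$, a contradiction.

So each edge returned increases $\nu(H)$ or enlarges $D(H)$. The latter happens at most $n$ times for each value of $\nu(H)$. ∎

## 4. Fractional certificates and enriching edges

In Sections 4 and 5, fix integers $r\ge2$ and $t$, a known matching $M$ of $G$, and a known number $\gamma\ge\nu(G)-|M|$. Put
$$b=r^2,\qquad\delta=\frac1r,\qquad k=\frac nb+\gamma,\qquad L=\lceil\log_2n\rceil,\qquad s=\min(n,2Lb).$$

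A set $B\subseteq V$ is *small with root* $h$ if $h\in B$, $|B|\le b$, and $B\setminus\{h\}$ is a union of edges of $M$. The root is determined by $B$. Let $\mathcal S_h$ be the family of small sets with root $h$. Let $\mathcal L$ be the family of all odd sets that are not small.

A pair *crosses* $B$ if exactly one of its ends lies in $B$. We consider vectors $w=(y,z)$ with a coordinate $y_v\in[0,1]$ for each vertex and a coordinate $z_B\ge0$ for each odd set. For a pair $e$, put
$$c_e(w)=\sum_{B:\ e\text{ crosses }B}z_B .$$
For a graph $H$, let $K(H)$ be the polytope of such vectors that satisfy
$$\sum_{B\ni v}z_B\le1\quad(v\in V),\qquad\sum_{B\in\mathcal L}z_B\le k,\qquad\sum_Bz_B-\sum_vy_v\ge t,\tag{1}$$
$$c_{uv}(w)\le y_u+y_v\quad(uv\in E(H)).\tag{2}$$

**Lemma 6.** If $M\subseteq H\subseteq G$ and $\operatorname{def}(H)\ge t$, then $K(H)\neq\emptyset$.

*Proof.* Let $B_1,\dots,B_c$ be the components of $H[D(H)]$. Let $y$ be the indicator of $A(H)$, and let $z$ be the indicator of $\{B_1,\dots,B_c\}$. Every constraint is immediate except the one on $\mathcal L$.

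Let $a_i$ be the number of vertices of $B_i$ that $M$ does not match inside $B_i$. This number is odd. Each such vertex is unmatched or is matched into $A(H)$. Therefore
$$\sum_ia_i\le n-2|M|+|A(H)|=c+2(\nu(H)-|M|)\le c+2\gamma .$$
So at most $\gamma$ components have $a_i\ge3$. At most $n/b$ components have more than $b$ vertices. All the others are small. ∎

Let $c_e^h(w)$ be the part of $c_e(w)$ contributed by $\mathcal S_h$, and let $g_e(w)$ be the part contributed by $\mathcal L$. For $T\subseteq V$, put
$$f_{e,T}(w)=\sum_{h\notin T}c_e^h(w).$$
These functions are linear in $w$, and by (1) they take values in $[0,2]$.

Define $\pi_v=\pi_v(w)\in\mathbb R^V$ by
$$\pi_v^h=\sum_{B\in\mathcal S_h,\ v\in B}z_B .$$
Then $\|\pi_v\|_1\le1$ and $|\pi_u^h-\pi_v^h|\le c^h_{uv}(w)$. So for $e=uv$, the following quantity is a lower estimate of $c_e(w)$:
$$\hat c_e(w)=\max_{|T|\le s}\Big(\sum_{h\in T}|\pi_u^h-\pi_v^h|+\tfrac12f_{e,T}(w)\Big)+(1-2\delta)\,g_e(w).\tag{3}$$

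**Definition.** The pair $uv$ is *enriching for* $w$ if $\hat c_{uv}(w)>y_u+y_v+1/n$.

The estimate (3) can be well below $c_e(w)$ on a single pair. The next proof shows that it still certifies almost the full weight of the small sets when summed over a matching.

**Lemma 7.** Suppose $w$ satisfies (1) and $\operatorname{def}(G)<t-1-2\delta k$. Then every maximum matching $N$ of $G$ contains an edge that is enriching for $w$.

*Proof.* Introduce a symbol $*$ that belongs to no set $B$, and put $\pi_*=0$. Let $N^+$ consist of $N$ and the pairs $v*$ for the vertices $v$ missed by $N$. Formula (3) makes sense for these pairs, and $\hat c_{v*}\le c_{v*}\le1$.

*Step 1: a walk from each root.* Fix $h\in V$ and put $v_0=h$. Given $v_{j-1}$, let $e_j=v_{j-1}u_j$ be the pair of $N^+$ containing it. If $u_j$ has an $M$-partner other than $h$, call that partner $v_j$ and continue. Otherwise stop. The walk follows the component of $M\cup N$ containing $h$, so it is finite and repeats no vertex.

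For $B\in\mathcal S_h$, let $x_j(B)=1$ if $v_j$ exists and lies in $B$, and let $x_j(B)=0$ otherwise. Thus $x_0(B)=1$. Since $B\setminus\{h\}$ is a union of edges of $M$, we have $u_j\in B$ exactly when $x_j(B)=1$. This includes the last $u_j$, which lies outside $B$.

Hence $e_j$ crosses $B$ exactly when $x_{j-1}(B)\ne x_j(B)$. Putting $p_j=\sum_{B\in\mathcal S_h}z_Bx_j(B)$, we also get
$$\pi^h_{v_{j-1}}-\pi^h_{u_j}=p_{j-1}-p_j .$$

*Step 2: cutting the walk.* Let $\ell\ge0$ and $B\in\mathcal S_h$. We claim that at least $x_\ell(B)+2x_{\ell+b}(B)$ of the pairs $e_j$ with $j>\ell$ cross $B$.

If $x_{\ell+b}(B)=0$, this holds because the sequence $x_j(B)$ is eventually zero. Suppose $x_{\ell+b}(B)=1$. Since $|B|\le b$, the sequence has a zero at some index in $[\ell,\ell+b)$. It changes value between that zero and $\ell+b$, and again after $\ell+b$. If $x_\ell(B)=1$, it also changes value between $\ell$ and that zero. This proves the claim.

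It follows that
$$\sum_{j\le\ell}|\pi^h_{v_{j-1}}-\pi^h_{u_j}|+\frac12\sum_{j>\ell}c^h_{e_j}\ \ge\ (p_0-p_\ell)+\frac{p_\ell+2p_{\ell+b}}2\ =\ p_0-\frac{p_\ell}2+p_{\ell+b}.\tag{4}$$

If some $\ell\in\{0,b,\dots,(L-1)b\}$ has $p_{\ell+b}\ge p_\ell/2$, let $\ell_h$ be such an $\ell$. Otherwise $p_{Lb}\le2^{-L}p_0\le1/n$, and we let $\ell_h=Lb$. In both cases the right side of (4) at $\ell=\ell_h$ is at least
$$p_0-\frac1{2n}=\sum_{B\in\mathcal S_h}z_B-\frac1{2n}.$$

*Step 3: summing.* For $e\in N^+$, let $T_e$ be the set of roots $h$ such that $e$ is among the first $\ell_h$ pairs of the walk from $h$. The direction and position of $e$ in a walk determine the root of that walk. Hence $|T_e|\le\min(n,2Lb)=s$.

Take $T=T_e$ in (3), and sum (4) over all roots. Every odd set is crossed by some pair of $N^+$, so $\sum_{e\in N^+}g_e\ge\sum_{B\in\mathcal L}z_B$. Together these give
$$\sum_{e\in N^+}\hat c_e(w)\ \ge\ \sum_Bz_B-\frac12-2\delta k .$$
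If no edge of $N$ were enriching, the left side would be at most $\sum_vy_v+\frac12+\operatorname{def}(G)$. By (1), this would give $t\le\operatorname{def}(G)+1+2\delta k$, contrary to the hypothesis. ∎

## 5. Enriching edges make progress

Put
$$\tau=\frac1{8n},\qquad\varepsilon=\frac\tau{10n},\qquad\Lambda=\ln\frac{20}\tau,\qquad\beta_1=\frac{72s\Lambda}{\eta^2},\qquad\beta_2=\frac{18\Lambda}{\delta^2}.$$
All vectors $w$ in this section satisfy (1).

### 5.1 A concave weight

Log-determinant regularizers for cut-like quantities appear in online learning, for example in [5]. We also average over random sets of roots, which lets us control $f_{e,T}$ for every small $T$ at once.

For $J\subseteq V$, define the positive semidefinite matrices
$$Y_J(w)=\sum_{h\in J}\sum_{B\in\mathcal S_h}z_B\mathbf 1_B\mathbf 1_B^{\mathsf T},\qquad Y_{\mathcal L}(w)=\sum_{B\in\mathcal L}z_B\mathbf 1_B\mathbf 1_B^{\mathsf T}.$$
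Let $J$ contain each vertex independently with probability $q=1/(2s)$, and put
$$R(w)=\beta_1\,\mathbb E_J\ln\det\big(I+Y_J(w)/\varepsilon\big)+\beta_2\ln\det\big(I+Y_{\mathcal L}(w)/\varepsilon\big).$$
The expectation is a finite sum, so $R$ is a fixed continuous concave function. The matrices $Y_J$ and $Y_{\mathcal L}$ have trace at most $n$. Hence
$$0\le R\le R_{\max}:=(\beta_1+\beta_2)\,n\ln(1+n/\varepsilon)=O(nr^2\log^3n).$$

Call $(F,\alpha)$ *controlled* if it is $(g_e,\delta)$, or $(f_{e,T},\eta)$ with $|T|\le s$, for some pair $e=uv$ of vertices.

**Lemma 8.** If $(F,\alpha)$ is controlled and $F(w')\ge(1+\alpha)F(w)+\tau$, then
$$R\Big(\frac{w+w'}2\Big)\ge\frac{R(w)+R(w')}2+\Lambda .$$

*Proof.* Write $F=F(w)$ and $F'=F(w')$. The hypothesis gives $2F+\tau\le2(F'-F)/\alpha$. Therefore
$$\rho:=\frac{F'-F}{F+F'+\tau}\ge\frac\alpha3 .$$

Let $P,P'$ be positive definite, with mean $\bar P$, and let $E=\frac12\bar P^{-1/2}(P'-P)\bar P^{-1/2}$. For any vector $\chi\ne0$,
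$$\ln\det\bar P-\frac{\ln\det P+\ln\det P'}2=-\frac12\ln\det(I-E^2)\ge\frac12\|E\|_{\rm op}^2\ge\frac12\left(\frac{\chi^{\mathsf T}(P'-P)\chi}{\chi^{\mathsf T}(P'+P)\chi}\right)^2.\tag{5}$$
We use $\chi=\mathbf 1_u-\mathbf 1_v$. Then $\chi^{\mathsf T}\chi=2$, and $(\chi^{\mathsf T}\mathbf 1_B)^2$ indicates whether $e$ crosses $B$. Every term of $R$ is concave, so it suffices to gain $\Lambda$ from some of the terms.

Suppose the function is $g_e$. Since $4\varepsilon\le\tau$, inequality (5) shows that the last term of $R$ gains at least $\beta_2\rho^2/2\ge\Lambda$.

Suppose the function is $f_{e,T}$. The event $J\cap T=\emptyset$ has probability at least $1/2$. Condition on it, and put
$$X=\sum_{h\in J}c_e^h(w),\qquad X'=\sum_{h\in J}c_e^h(w'),\qquad W=X+X'+4\varepsilon .$$
Then $\mathbb EX=qF$ and $\mathbb EX'=qF'$. Also $0\le X+X'\le F+F'$, so $\mathbb E(X+X')^2\le q(F+F')^2$. Since $4\varepsilon\le\tau\sqrt q$, Minkowski's inequality gives $\mathbb EW^2\le q(F+F'+\tau)^2$. By Cauchy–Schwarz,
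$$\mathbb E\Big(\frac{X'-X}W\Big)^2\ge\frac{(\mathbb E(X'-X))^2}{\mathbb EW^2}\ge q\rho^2 .$$
By (5), the first term of $R$ gains at least $\beta_1q\rho^2/4\ge\Lambda$. ∎

### 5.2 The volume and the centre

Let $\xi_1,\dots,\xi_m$ be an orthonormal basis of the space $U$ of Lemma 4. The *sketch* $\sigma(w)$ lists the numbers $y_v$ and $\langle\xi_i,\pi_v\rangle$ for all $v$ and $i$. It is linear in $w$ and lies in $[-1,1]^d$, where
$$d=n(m+1)=O(nr^2\log^2n).$$

For $\theta\in\mathbb R^d$, define
$$K(H,\theta)=\{w\in K(H):\|\sigma(w)-\theta\|_\infty\le\varepsilon\},$$
$$\Phi_H(\theta)=\max_{w\in K(H,\theta)}R(w),\qquad Z(H)=\int_{\mathbb R^d}\exp\Phi_H(\theta)\,d\theta .$$
The maximum over an empty set is $-\infty$. The function $\Phi_H$ is concave, because $R$ is concave and the constraints are jointly convex in $(w,\theta)$.

Assume from now on that $K(H)\ne\emptyset$. Then $\Phi_H\ge0$ on some cube of side $2\varepsilon$, and $\Phi_H=-\infty$ outside $[-2,2]^d$. Hence
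$$(2\varepsilon)^d\le Z(H)\le4^d\exp R_{\max}.\tag{6}$$

Let $\theta$ be random with the log-concave density $\exp\Phi_H/Z(H)$. Let $w(\theta)$ be the lexicographically first maximizer of $R$ on $K(H,\theta)$; this is a Borel function of $\theta$. The *centre* of $H$ is
$$\bar w=\mathbb E\,w(\theta)\in K(H).$$
Call $w'\in K(H,\theta)$ *near-optimal at* $\theta$ if $R(w')\ge\Phi_H(\theta)-1$.

The sketch does not determine the controlled functions, but they are concentrated anyway. The use of Prékopa–Leindler to prove concentration follows Maurey [13].

**Lemma 9.** Let $(F,\alpha)$ be controlled. With probability at least $9/10$, every $w'$ that is near-optimal at $\theta$ satisfies
$$F(w')\ge(1-2\alpha)F(\bar w)-3\tau .$$

*Proof.* Choose a quantile $a\ge0$ with $\Pr[F(w(\theta))\le a]\ge1/10$ and $\Pr[F(w(\theta))\ge a]\ge9/10$. Within the set where $\Phi_H$ is finite, let
$$\Omega_0=\{\theta:F(w(\theta))\le a\},\qquad\Omega_1=\{\theta:F(w(\theta))\ge(1+\alpha)a+\tau\}.$$

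Take $\theta_0\in\Omega_0$ and $\theta_1\in\Omega_1$. The midpoint of $w(\theta_0)$ and $w(\theta_1)$ lies in $K(H,\frac{\theta_0+\theta_1}2)$. By Lemma 8,
$$\Phi_H\Big(\frac{\theta_0+\theta_1}2\Big)\ge\frac{\Phi_H(\theta_0)+\Phi_H(\theta_1)}2+\Lambda .$$
Apply Prékopa–Leindler with $f_i=\mathbf 1_{\Omega_i}\exp\Phi_H$ and $f=\exp(\Phi_H-\Lambda)$. It gives
$$\Pr[\Omega_0]\Pr[\Omega_1]\le\exp(-2\Lambda)\le\tau/20 .$$
So $\Pr[\Omega_1]\le\tau/2$. Since $F$ is linear and at most $2$,
$$F(\bar w)=\mathbb EF(w(\theta))\le(1+\alpha)a+2\tau.\tag{7}$$

Now suppose $F(w(\theta))\ge a$, which has probability at least $9/10$. Let $w'$ be near-optimal at $\theta$. If $F(w(\theta))\ge(1+\alpha)F(w')+\tau$, then by Lemma 8 the midpoint of $w'$ and $w(\theta)$ has
$$R\ge\Phi_H(\theta)-\tfrac12+\Lambda>\Phi_H(\theta).$$
This is impossible, since that midpoint lies in $K(H,\theta)$. Hence $a\le(1+\alpha)F(w')+\tau$. With (7), this gives
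$$F(w')\ge(1+\alpha)^{-2}F(\bar w)-3\tau\ge(1-2\alpha)F(\bar w)-3\tau.\qquad∎$$

**Lemma 10.** If $e=uv$ is enriching for the centre $\bar w$ of $H$, then $Z(H+e)\le0.9\,Z(H)$.

*Proof.* Let $T$ attain the maximum in (3) for $\bar w$, and write $f=f_{e,T}$ and $g=g_e$. Bars denote values at $\bar w$.

By Lemma 4, choose $\varphi\in U$ with $\varphi_h=\operatorname{sign}(\bar\pi_u^h-\bar\pi_v^h)$ for $h\in T$, and $|\varphi_h|\le\eta$ for $h\notin T$. Define the linear function
$$\mu(w)=\langle\varphi,\pi_u-\pi_v\rangle-y_u-y_v .$$
The bound $|\pi_u^h-\pi_v^h|\le c_e^h$ gives two inequalities. For every $w$,
$$c_e(w)-y_u-y_v\ge\mu(w)+(1-\eta)f(w)+g(w).\tag{8}$$
At the centre,
$$\mu(\bar w)\ge\sum_{h\in T}|\bar\pi_u^h-\bar\pi_v^h|-\eta\bar f-\bar y_u-\bar y_v.\tag{9}$$

Since $\varphi\in U$, we can write $\mu=\lambda\circ\sigma$ for a linear functional $\lambda$ on $\mathbb R^d$. The coefficients of $\varphi$ in the basis $(\xi_i)$ have $\ell_1$-norm at most $\sqrt m\|\varphi\|_2\le n$. So the coefficients of $\lambda$ have $\ell_1$-norm at most $2n+2\le4n$. It follows that
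$$|\mu(w)-\lambda(\theta)|\le4n\varepsilon\le\tau/2\qquad\text{for all }w\in K(H,\theta).$$
In particular, $\mathbb E\lambda(\theta)\ge\mu(\bar w)-\tau/2$. By Grünbaum's inequality, with probability at least $1/\mathrm e$ every $w'\in K(H,\theta)$ has $\mu(w')\ge\mu(\bar w)-\tau$.

Intersect this event with the events of Lemma 9 for $(f,\eta)$ and $(g,\delta)$. The intersection $\Omega$ has probability at least $1/\mathrm e-1/5>1/6$.

Let $\theta\in\Omega$, and let $w'=(y',z')$ be near-optimal at $\theta$. Note that $(1-\eta)(1-2\eta)-\eta=17/32\ge1/2$. By (8) and (9),
$$\begin{aligned}
c_e(w')-y'_u-y'_v&\ge\mu(\bar w)+(1-\eta)(1-2\eta)\bar f+(1-2\delta)\bar g-7\tau\\
&\ge\hat c_e(\bar w)-\bar y_u-\bar y_v-7\tau\\
&>\frac1n-7\tau>0 .
\end{aligned}$$
Thus $w'$ violates constraint (2) for $e$.

So $\Phi_{H+e}\le\Phi_H-1$ on $\Omega$, while $\Phi_{H+e}\le\Phi_H$ everywhere. Therefore
$$\frac{Z(H+e)}{Z(H)}\le1-\frac{1-1/\mathrm e}6<0.9.\qquad∎$$

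## 6. The algorithm

Given $r$, $M$ and $\gamma$, the procedure **Test**$(t)$ starts with $H=(V,M)$ and repeats the following steps.

1. If $\operatorname{def}(H)<t$, *succeed* and return a maximum matching of $H$.
2. Compute the centre $\bar w$ of $H$, and query the set of all pairs that are enriching for $\bar w$.
3. If the query returns no edge, *fail*. Otherwise add the edge to $H$.

Whenever step 2 is reached, $K(H)\ne\emptyset$ by Lemma 6. So the centre exists and (6) holds. The centre is a function of known data, so the procedure is deterministic.

By Lemma 10 and (6), the number of queries is
$$O\big(d\ln(2/\varepsilon)+R_{\max}\big)=O(nr^2\log^3n).$$
By Lemma 7, if Test$(t)$ fails then $t\le\operatorname{def}(G)+1+2\delta k$.

**Proof of Theorem 3.** Test$(0)$ cannot succeed, and Test$(n+1)$ succeeds at once. Run a binary search that keeps a failing lower endpoint and a succeeding upper endpoint. This needs no monotonicity in $t$. After $O(\log n)$ tests, we have a value $t$ that fails while $t+1$ succeeds.

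The matching $M'$ returned for $t+1$ satisfies
$$n-2|M'|\le t\le\operatorname{def}(G)+1+2\delta k .$$
Substituting $\delta=1/r$ and $k=n/r^2+\gamma$ gives
$$\nu(G)-|M'|\le\gamma':=\frac12+\frac n{r^3}+\frac\gamma r .$$

Start with $M=\emptyset$ and $\gamma=n$, and replace $(M,\gamma)$ by $(M',\gamma')$ three times. The final error is at most
$$\frac n{r^3}+\Big(\frac12+\frac n{r^3}\Big)\Big(1+\frac1r+\frac1{r^2}\Big)\le\frac{3n}{r^3}+1 .$$
The total number of queries is $O(nr^2\log^4n)$. ∎

**Proof of Theorem 1.** Apply Theorem 3 with $r=\lceil n^{1/5}\rceil$. This uses $O(n^{7/5}\log^4n)$ queries and leaves an error of $O(n^{2/5})$. Lemma 5 finishes with $O(n^{7/5})$ further queries. ∎

**Proof of Corollary 2.**

1. Both players run the algorithm. For each search query, each player sends one of their own edges in the queried set, or reports that they have none. If both send an edge, they use the first player's. This costs $O(\log n)$ bits per query.
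2. A search query is simulated by binary search with $O(\log n)$ OR queries.
3. Answer each search query by scanning its pairs in a fixed order until an edge is found. Remember every matrix entry read, so that none is read twice. In total at most $\binom n2$ entries are read, and each search query reads at most one new entry equal to $1$. The rule "always guess $0$" is therefore wrong $O(n^{7/5}\log^4n)$ times. The theorem of Lin and Lin gives a quantum algorithm with
$$O\Big(\sqrt{n^2\cdot n^{7/5}\log^4n}\Big)=O(n^{17/10}\log^2n)$$
queries. ∎
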